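\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cf}{\operatorname{cf}}
\newcommand{\pcf}{\operatorname{pcf}}
\newcommand{\pp}{\operatorname{pp}}
\newcommand{\PP}{\operatorname{PP}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gc}{\mathfrak{c}}
\newcommand{\gd}{\mathfrak{d}}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{MainClaim}[Theorem]{Main Claim}
\newtheorem{Conclusion}[Theorem]{Conclusion}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Discussion}[Theorem]{Discussion}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\newtheorem{Notation}[Theorem]{Notation}
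\newtheorem{Observation}[Theorem]{Observation}

\begin{document}

\title{Square bracket relations at the power of a singular cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether Sierpi\'nski's relation $2^\mu\nrightarrow[\mu^+]^2_2$ holds
with more than two colours when $\mu$ is a singular strong limit of
countable cofinality. At regular $\mu$ the relation with three colours can
fail, by a theorem of Shelah. We prove in ZFC that if $\aleph_\omega$ is a
strong limit, then
$2^{\aleph_\omega}\nrightarrow[\aleph_{\omega+1}]^2_{\aleph_0}$, whatever the
value of $2^{\aleph_\omega}$.

For an arbitrary singular strong limit $\mu$ of countable cofinality we obtain
$\lambda\nrightarrow[\mu^+]^2_{\aleph_0}$ for all $\lambda<\pp(\mu)$. We also
show that $2^\mu\nrightarrow[\mu^+]^2_3$, except possibly when $\mu$ is a
fixed point of the aleph function at which the equality $\pp(\mu)=^+2^\mu$
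fails.\footnote{Keywords: square bracket partition relation, singular
cardinal, oscillation, pcf theory.

MSC 2020: 03E02, 03E04, 03E05.}
\end{abstract}

\section{Introduction}

Sierpi\'nski's argument \cite{Si} gives, for every infinite cardinal $\mu$, a
colouring of the pairs from $2^\mu$ with two colours such that both colours
appear on every set of size $\mu^+$. The problem of whether one can do this
with three colours, that is, whether
\begin{equation}\label{three}
2^\mu\nrightarrow[\mu^+]^2_3,
\end{equation}
has a long history. If $2^\mu=\mu^+$, then even $\mu^+$ colours are possible,
by Erd\H{o}s, Hajnal and Rado \cite{EHR}. Whether (\ref{three}) holds for
$\mu=\aleph_0$ without any such assumption is Problem 15(a) in the list of
Erd\H{o}s and Hajnal \cite{EH}. Shelah \cite{Sh276} showed that it can fail.
He extended this to cardinals $\mu=\mu^{<\mu}$ (\cite{Sh288}, \cite{Sh546}),
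and he has recently removed the large cardinal assumptions \cite{Sh1258}.
These results also reach singular cardinals which are not strong limits. For
example, by \cite{Sh1258} it is consistent that
$2^{\aleph_0}\rightarrow[\aleph_{\omega+1}]^2_3$, and then (\ref{three}) fails
at $\mu=\aleph_\omega$. They leave open the case of a singular strong limit
$\mu$ with $2^\mu>\mu^+$. We study this case for $\mu$ of countable cofinality,
and find that the answer goes the other way. Our main result,
Theorem \ref{main}, includes the following theorem of ZFC:
\[
\text{if $\aleph_\omega$ is a strong limit, then }\
2^{\aleph_\omega}\nrightarrow[\aleph_{\omega+1}]^2_{\aleph_0}.
\]
As we have just seen, the hypothesis cannot be omitted. The cardinal
$2^{\aleph_\omega}$ cannot be increased, by the Erd\H{o}s--Rado theorem. Nor can
$\aleph_{\omega+1}$ be decreased, since $\mu\rightarrow[\mu]^2_3$ for every
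strong limit $\mu$ of countable cofinality \cite{EHR}.

The closest earlier results are the colourings derived from scales by
Todor\v{c}evi\'c \cite{To86} and Shelah \cite[II, \S4]{Shg}. A scale of length
$\lambda$ in a product of regular cardinals cofinal in $\mu$ gives
$\lambda\nrightarrow[\lambda]^2_{\cf(\mu)}$, and in particular
$\mu^+\nrightarrow[\mu^+]^2_{\cf(\mu)}$. Those proofs use the fact that the set
on which the colours are sought is cofinal in the scale. When $\lambda>\mu^+$,
every set of size $\mu^+$ is bounded in the scale. On such a set the
coordinates need not vary independently. They fall into blocks, which may be
interleaved and which depend on the set, so the colouring cannot refer to them.
We overcome this by a parity argument which works for all partitions of
$\omega$ into finite blocks at once. A second difficulty is that a scale of
length $2^\mu$ modulo the ideal of finite sets is not known to exist, even for
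$\mu=\aleph_\omega$. Where such a scale is missing, we assemble the colouring
from countably many colourings of smaller cardinals.

Several of the tools have been used before. Colouring a pair of functions by
their oscillation is due to Todor\v{c}evi\'c (see \cite{To89}), and reading a
colour from the divisors of an oscillation number occurs in Moore \cite{Mo}.
Todor\v{c}evi\'c and Zhang \cite{TZ} use oscillation to realise all colours on
sets which are stationary in their supremum, whereas the sets considered here
are arbitrary. Claim \ref{limit} is a version of a lemma of Shelah
\cite[\S6]{Sh430}, and Claim \ref{rank} adapts his argument that approachable
points are good points of a scale (see \cite{Ei10}). The results of pcf theory
which we need are all due to Shelah, and are stated in Facts \ref{pcf} and
\ref{pp}.

We do not settle the problem for every $\mu$ of countable cofinality. The case
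of (\ref{three}) which remains is that of a fixed point $\mu=\aleph_\mu$ at
which $\pp(\mu)=^+2^\mu$ fails. We know of no model with such a strong limit
cardinal. Whether $\pp(\mu)<2^\mu$ is possible is an instance of Shelah's
``cov versus pp'' problem (see \cite{Ei19}). For $\aleph_0$ colours there are
further exceptions, listed in Theorem \ref{main}(2). None of these exceptions
concerns $\aleph_\omega$, or any $\aleph_\delta$ with $\delta$ countable.

In \S\ref{frame} we construct the colourings from suitable families of
functions. That section is elementary and uses no pcf theory. In \S\ref{power}
we show that the required families exist.

\begin{Notation}
The relation $\lambda\nrightarrow[\kappa]^2_\sigma$ says that some
$c:[\lambda]^2\to\sigma$ takes all $\sigma$ values on $[Y]^2$ for every
$Y\subseteq\lambda$ of size $\kappa$. It is preserved when $\lambda$ or $\sigma$
is decreased, and it holds vacuously when $\lambda<\kappa$.

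For ordinal-valued functions, ``$f<g$ on $B$'' means that $f(i)<g(i)$ for every
$i\in B$. The relation $f\le g$ and suprema of functions are understood
pointwise. We write $<_D$ for comparison modulo an ultrafilter $D$, and $<^*$
for comparison modulo the finite sets. If $f\ne g$ are defined on the same set
of ordinals, $\Delta(f,g)$ is the first place where they differ. The class of
infinite regular cardinals is denoted by $\Reg$.
\end{Notation}

\section{The general method of colouring}\label{frame}

\begin{Hypothesis}\label{hyp}
For the rest of the paper, $\mu$ is a strong limit cardinal with
$\aleph_0=\cf(\mu)<\mu$.
\end{Hypothesis}

\begin{Definition}\label{defs}
Let $I$ be a nonempty set with $|I|<\mu$.
\begin{description}
\item[(1)] A \emph{box} is a product $\prod_{i\in I}A_i$, where each $A_i$ is a
set of ordinals with $|A_i|\le\mu$.
\item[(2)] Let $Y$ be a set of ordinals of order type $\mu^+$, and let
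$f_\alpha:I\to\Ord$ for $\alpha\in Y$. A \emph{limit point} of
$\langle f_\alpha:\alpha\in Y\rangle$ is a pair $(w,g)$ such that
$w\subseteq I$, $g:I\to\Ord$, the ordinal $g(i)$ is a nonzero limit for each
$i\in I\setminus w$, and for every $h\in\prod_{i\in I\setminus w}g(i)$ the set
\[
Y_h=\{\alpha\in Y:\ f_\alpha\rest w=g\rest w\text{ and }
h<f_\alpha<g\text{ on }I\setminus w\}
\]
is unbounded in $Y$.
\end{description}
\end{Definition}

\begin{Claim}\label{limit}
Suppose that $\bar f=\langle f_\alpha:\alpha\in Y\rangle$ is as in Definition
\ref{defs}(2) and that all the $f_\alpha$ lie in one box. Then $\bar f$ has a
limit point $(w,g)$ with $\cf(g(i))<\mu$ for all $i\in I\setminus w$.
\end{Claim}

\begin{proof}
We may assume that $Y=\mu^+$. Let $\kappa=|I|+\aleph_0$ and let $\chi$ be a large
regular cardinal. Choose $M\prec(H(\chi),\in)$ of size $2^\kappa<\mu$, closed
under $\kappa$-sequences, with $I\cup\{I,\bar f\}\subseteq M$. Fix $\beta<\mu^+$
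above $\sup(M\cap\mu^+)$. Since $M$ contains an ordinal above all values of all
the $f_\alpha$, we can define
\[
g(i)=\min\{\gamma\in M\cap\Ord:\gamma\ge f_\beta(i)\},\qquad
w=\{i\in I:g(i)=f_\beta(i)\}.
\]
By the closure of $M$, both $g$ and $w$ belong to $M$. If $i\notin w$, then
$g(i)>f_\beta(i)$. Moreover, $g(i)$ is not a successor, since its predecessor
would be in $M$.

Suppose that $(w,g)$ is not a limit point. By elementarity there is $h\in M$ such
that $Y_h$ is bounded in $\mu^+$, and then it has a bound in $M$. For $i\notin w$
we have $h(i)\in M\cap g(i)$, so $h(i)<f_\beta(i)<g(i)$. Hence $\beta\in Y_h$, a
contradiction.

Finally, let $\prod_{i\in I}A_i$ be the given box and let $i\notin w$. As $(w,g)$
is a limit point, $A_i\cap g(i)$ is cofinal in $g(i)$. So $\cf(g(i))\le\mu$, and
the inequality is strict because $\mu$ is singular.
\end{proof}

\begin{Definition}\label{blocks}
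Let $\bar f$ and $(w,g)$ be as in Claim \ref{limit}. Since $\mu$ is a strong
limit, we can fix cardinals $0=\theta_0<\theta_1<\theta_2<\cdots$ with supremum
$\mu$ such that $\theta_k^{|I|}=\theta_k\ge\aleph_0$ for $k\ge1$. The
\emph{blocks} are the sets
\[
B_k=\{i\in I\setminus w:\ \theta_k<\cf(g(i))\le\theta_{k+1}\}\qquad(k<\omega).
\]
They are pairwise disjoint, their union is $I\setminus w$, and some of them may
be empty. We write $B_{\ge k}=\bigcup_{l\ge k}B_l$.
\end{Definition}

\begin{Claim}\label{patterns}
In the situation of Definition \ref{blocks}, for every finite $u\subseteq\omega$
there are $\alpha<\beta$ in $Y$ such that
\begin{description}
\item[(a)] $f_\alpha\rest w=f_\beta\rest w$,
\item[(b)] $f_\alpha>f_\beta$ on $B_k$ for every $k\in u$,
\item[(c)] $f_\alpha<f_\beta$ on $B_k$ for every $k\in\omega\setminus u$.
\end{description}
\end{Claim}

\begin{proof}
Let
\[
S=\{\alpha\in Y:\ f_\alpha\rest w=g\rest w\text{ and }f_\alpha<g
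\text{ on }I\setminus w\}.
\]
Call $T\subseteq S$ \emph{$k$-large} if for every $h\in\prod_{i\in B_{\ge k}}g(i)$
the set of $\alpha\in T$ with $h<f_\alpha$ on $B_{\ge k}$ is unbounded in $Y$.
Thus $S$ is $0$-large. We first prove the following.
\begin{description}
\item[$(*)$] If $T$ is $k$-large and $p\in\prod_{i\in B_k}g(i)$, then for some
$q\in\prod_{i\in B_k}g(i)$ the set
$T(p,q)=\{\alpha\in T:p<f_\alpha<q\text{ on }B_k\}$ is $(k+1)$-large.
\end{description}
For $i\in B_k$ choose a cofinal $C_i\subseteq g(i)$ of size at most
$\theta_{k+1}$, and let $Q=\prod_{i\in B_k}C_i$. Then $|Q|\le\theta_{k+1}$.
Suppose that no $q\in Q$ is as required. For each $q\in Q$ choose
$h_q\in\prod_{i\in B_{\ge k+1}}g(i)$ and $\zeta_q\in Y$ such that no
$\alpha\in T(p,q)$ above $\zeta_q$ has $h_q<f_\alpha$ on $B_{\ge k+1}$. As
$\cf(g(i))>\theta_{k+1}$ for $i\in B_{\ge k+1}$, the function
$h=\sup_{q\in Q}h_q$ is below $g$ on $B_{\ge k+1}$. Since $T$ is $k$-large, there
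is $\alpha\in T$ above all the $\zeta_q$ with $p<f_\alpha$ on $B_k$ and
$h<f_\alpha$ on $B_{\ge k+1}$. For some $q\in Q$ we have $f_\alpha<q$ on $B_k$.
This contradicts the choice of $h_q$ and $\zeta_q$, and proves $(*)$.

Next we choose decreasing sequences $\langle T^0_k:k<\omega\rangle$ and
$\langle T^1_k:k<\omega\rangle$ such that $T^0_k$ and $T^1_k$ are $k$-large,
starting with $T^0_0=T^1_0=S$. If $k\notin u$, apply $(*)$ to $T^0_k$ and the zero
function to get $T^0_{k+1}=T^0_k(0,q)$. Then apply $(*)$ to $T^1_k$ and $q$ to get
$T^1_{k+1}=T^1_k(q,q')$. This ensures that $f_\alpha<f_\beta$ on $B_k$ whenever
$\alpha\in T^0_{k+1}$ and $\beta\in T^1_{k+1}$. If $k\in u$, do the same with the
two sets interchanged.

Let $m$ be larger than every element of $u$, and pick $\alpha\in T^0_m$. Since
$T^1_m$ is $m$-large, there is $\beta\in T^1_m$ above $\alpha$ with
$f_\alpha<f_\beta$ on $B_{\ge m}$. This pair satisfies (a)--(c).
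\end{proof}

\begin{Definition}
For a nonempty finite $F\subseteq\omega$, let $\osc(F)$ be the number of maximal
intervals of $\omega$ contained in $F$. Let $v(F)$ be the largest $r$ such that
$2^r$ divides $\osc(F)$.
\end{Definition}

\begin{Claim}\label{parity}
Let $L_0\subseteq L_1\subseteq\cdots$ be finite sets with union $\omega$, and let
$r,k^*<\omega$. Then there are $t<\omega$ and $k^*\le k_0<k_1<\dots<k_{2t}$ such
that the set
\[
F=L_{k_0}\cup\bigcup_{1\le j\le t}\bigl(L_{k_{2j}}\setminus L_{k_{2j-1}}\bigr)
\]
is nonempty and $v(F)=r$.
\end{Claim}

\begin{proof}
For $A\subseteq\omega$, let $\partial A$ be the set of $n<\omega$ such that exactly
one of $n$ and $n+1$ is in $A$. The operation $\partial$ commutes with symmetric
differences. If $A$ is finite and $0\in A$, then $|\partial A|=2\osc(A)-1$, which
is odd.

The $L_k$ exhaust $\omega$, so $0\in L_k$ for all large $k$, and
$\min(\partial L_k)$ tends to infinity. Hence there are an infinite
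$K\subseteq\omega\setminus k^*$ and an odd number $s$ such that the sets
$\partial L_k$ for $k\in K$ are pairwise disjoint, and for all $k\in K$ we have
\[
0\in L_k\qquad\text{and}\qquad|\partial L_k|\equiv s\pmod{2^{r+2}}.
\]
Since $s$ is odd, there is a positive integer $m$ with
$ms\equiv2^{r+1}-1\pmod{2^{r+2}}$. This $m$ is odd, say $m=2t+1$. Take any
$k_0<\dots<k_{2t}$ in $K$. The resulting $F$ contains $0$ and is the symmetric
difference of $L_{k_0},\dots,L_{k_{2t}}$. So $\partial F$ is the disjoint union of
the sets $\partial L_{k_j}$, and
\[
2\osc(F)=|\partial F|+1\equiv ms+1\equiv2^{r+1}\pmod{2^{r+2}}.
\]
Therefore $v(F)=r$.
\end{proof}

\begin{MainClaim}\label{point}
Suppose that $\lambda_n\nrightarrow[\mu^+]^2_{\aleph_0}$ for each $n<\omega$, and
that $\langle f_\alpha:\alpha<\lambda\rangle$ is a sequence of distinct members of
$\prod_{n<\omega}\lambda_n$ satisfying at least one of the following:
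\begin{description}
\item[(A)] $f_\alpha<^*f_\beta$ whenever $\alpha<\beta<\lambda$,
\item[(B)] no box contains $\mu^+$ of the functions $f_\alpha$.
\end{description}
Then $\lambda\nrightarrow[\mu^+]^2_{\aleph_0}$.
\end{MainClaim}

\begin{proof}
Let $c_n$ witness $\lambda_n\nrightarrow[\mu^+]^2_{\aleph_0}$. Given
$\alpha<\beta<\lambda$, put $n=\Delta(f_\alpha,f_\beta)$ and
$F_{\alpha\beta}=\{i<\omega:f_\alpha(i)\ge f_\beta(i)\}$, and define
\[
c\{\alpha,\beta\}=
\begin{cases}
c_n\{f_\alpha(n),f_\beta(n)\}&\text{if }f_\alpha(n)<f_\beta(n),\\
v(F_{\alpha\beta})&\text{if }f_\alpha(n)>f_\beta(n)
 \text{ and }F_{\alpha\beta}\text{ is finite},\\
0&\text{otherwise.}
\end{cases}
\]
Let $Y\subseteq\lambda$ have order type $\mu^+$ and let $r<\omega$. We find a pair
of colour $r$ in $Y$.

\medskip\noindent
\emph{Case 1: for some $n$, the set $\{f_\alpha(n):\alpha\in Y\}$ has size
$\mu^+$.}
Take the least such $n$. There are at most $\mu$ restrictions $f_\alpha\rest n$
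with $\alpha\in Y$. So for some $s$ the set
$\{f_\alpha(n):\alpha\in Y,\ f_\alpha\rest n=s\}$ has size $\mu^+$. Let $Z$ consist
of its first $\mu^+$ elements. Both $Y$ and $Z$ have the regular order type $\mu^+$,
so we can choose by recursion a set $Y'\subseteq Y$ of size $\mu^+$ such that
$f_\alpha\rest n=s$ for $\alpha\in Y'$, and $\alpha\mapsto f_\alpha(n)$ is a
strictly increasing map from $Y'$ into $Z$. For $\alpha<\beta$ in $Y'$ we then have
$c\{\alpha,\beta\}=c_n\{f_\alpha(n),f_\beta(n)\}$. By the choice of $c_n$, one of
these values is $r$.

\medskip\noindent
\emph{Case 2: there is no such $n$.}
Then the functions $f_\alpha$ for $\alpha\in Y$ lie in a box, so (B) fails and (A)
holds. Take a limit point $(w,g)$ and blocks $B_k$ as in Claim \ref{limit} and
Definition \ref{blocks}, with $I=\omega$. For each $k$, Claim \ref{patterns} with
$u=\{k\}$ gives $\alpha<\beta$ with $F_{\alpha\beta}=w\cup B_k$. By (A), this set is
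finite. So the sets
\[
L_k=w\cup\bigcup_{l<k}B_l
\]
are finite and increase to $\omega$. Let $n=\min(\omega\setminus w)$ and choose
$k^*$ with $n\in L_{k^*}$. Claim \ref{parity} gives a set $F\supseteq L_{k^*}$ with
$v(F)=r$, which has the form $w\cup\bigcup_{k\in u}B_k$ for a finite $u$. Apply
Claim \ref{patterns} to this $u$. We get $\alpha<\beta$ in $Y$ such that
$F_{\alpha\beta}=F$, and $f_\alpha$ and $f_\beta$ agree exactly on $w$. Hence
$\Delta(f_\alpha,f_\beta)=n$. Since $n\in F\setminus w$, we have
$f_\alpha(n)>f_\beta(n)$, and so $c\{\alpha,\beta\}=v(F)=r$.
\end{proof}

Taking $\lambda_n=\mu$ for all $n$, we obtain the following.

\begin{Conclusion}\label{scale}
If there is a $<^*$-increasing sequence of length $\lambda$ in ${}^\omega\mu$, then
$\lambda\nrightarrow[\mu^+]^2_{\aleph_0}$.
\end{Conclusion}

For three colours the blocks need not be finite, and a much weaker assumption is
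enough.

\begin{Claim}\label{threecol}
Suppose that $\emptyset\ne\ga\subseteq\Reg\cap\mu$ and $|\ga|<\mu$. Let
$\lambda=\cf(\prod\ga,\le)$. Then $\lambda\nrightarrow[\mu^+]^2_3$.
\end{Claim}

\begin{proof}
No set of fewer than $\lambda$ functions is cofinal in $\prod\ga$. So we can choose
$f_\alpha\in\prod\ga$ for $\alpha<\lambda$ such that $f_\beta\not\le f_\alpha$
whenever $\alpha<\beta$. For $\alpha<\beta$ and $i=\Delta(f_\alpha,f_\beta)$, let
\[
c\{\alpha,\beta\}=
\begin{cases}
0&\text{if }f_\alpha\le f_\beta,\\
1&\text{if }f_\alpha(i)>f_\beta(i),\\
2&\text{otherwise.}
\end{cases}
\]
Let $Y\subseteq\lambda$ have order type $\mu^+$. As $\prod\ga$ is a box, we have a
limit point $(w,g)$ of $\langle f_\alpha:\alpha\in Y\rangle$ and blocks $B_k$. The
set $\{k:B_k\ne\emptyset\}$ is infinite. Otherwise we could take it as $u$ in Claim
\ref{patterns} and obtain $\alpha<\beta$ with $f_\beta\le f_\alpha$.

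Let $B_k$ be the block containing $\min(\ga\setminus w)$, and let $B_l$ be another
nonempty block. Claim \ref{patterns} with $u=\emptyset$, $u=\{k\}$ and $u=\{l\}$
gives pairs in $Y$ of colours $0$, $1$ and $2$ respectively.
\end{proof}

\begin{Observation}\label{singular}
If $\lambda$ is singular and $\kappa\nrightarrow[\mu^+]^2_{\aleph_0}$ for every
cardinal $\kappa<\lambda$, then $\lambda\nrightarrow[\mu^+]^2_{\aleph_0}$.
\end{Observation}

\begin{proof}
Partition $\lambda$ into $\cf(\lambda)$ pieces of size less than $\lambda$. Colour
the pairs inside a piece by a witness for that piece. Colour the other pairs by
applying a witness for $\cf(\lambda)$ to the indices of the two pieces. A set of
size $\mu^+$ either has $\mu^+$ points in one piece or meets $\mu^+$ pieces, so it
realises all colours.
\end{proof}

\section{Colourings of $2^\mu$}\label{power}

For a set $\ga$ of regular cardinals and an ultrafilter $D$ on $\ga$, we call
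$\cf(\prod\ga/D)$ the \emph{cofinality of $D$}. The set of these cofinalities is
$\pcf(\ga)$. Let $\PP(\mu)$ be the set of cofinalities of ultrafilters $D$ on
countable sets $\ga\subseteq\Reg\cap\mu$ such that every member of $D$ is unbounded
in $\mu$. The pseudopower of $\mu$ is $\pp(\mu)=\sup\PP(\mu)$, and
$\mu^+\le\pp(\mu)\le2^\mu$. The equality $\pp(\mu)=^+2^\mu$ means that $\PP(\mu)$
contains every regular cardinal in $(\mu,2^\mu]$.

\begin{Theorem}\label{main}
Let $\mu$ be a singular strong limit cardinal of cofinality $\aleph_0$.
\begin{description}
\item[(1)] If $\mu=\kappa^{+\delta}$ for some cardinal $\kappa<\mu$ and countable
ordinal $\delta$, then $2^\mu\nrightarrow[\mu^+]^2_{\aleph_0}$. In particular, this
applies to $\mu=\aleph_\omega$.
\item[(2)] $\lambda\nrightarrow[\mu^+]^2_{\aleph_0}$ for every $\lambda<\pp(\mu)$.
The same holds for $\lambda=\pp(\mu)$, except possibly when $\pp(\mu)$ is weakly
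inaccessible or is the successor of a singular cardinal of uncountable cofinality.
\item[(3)] If $\mu<\aleph_\mu$, or if $\pp(\mu)=^+2^\mu$, then
$2^\mu\nrightarrow[\mu^+]^2_3$.
\end{description}
\end{Theorem}

\noindent\textbf{Proof.}
We begin with the results that we quote. A nonempty set $\ga\subseteq\Reg$ is
\emph{progressive} if $|\ga|<\min(\ga)$.

\begin{Fact}[Shelah \cite{Shg}; see also \cite{AM}, \cite{BM}]\label{pcf}
Let $\ga$ be progressive.
\begin{description}
\item[(1)] $|\pcf(\ga)|\le2^{|\ga|}$, and $\pcf(\ga)$ has a largest element, which
equals $\cf(\prod\ga,\le)$.
\item[(2)] Let $\tau\in\pcf(\ga)$. Then $\tau=\max\pcf(\gb)$ for some
$\gb\subseteq\ga$. There is also a sequence
$\langle f^\tau_\gamma:\gamma<\tau\rangle$ in $\prod\ga$ which is $<_D$-increasing
for every ultrafilter $D$ on $\ga$ of cofinality $\tau$, and such that for each
$x\in\prod\ga$ there is one $\gamma$ with $x<_Df^\tau_\gamma$ for all these $D$.
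(Take a scale on the generator for $\tau$ modulo $J_{<\tau}[\ga]$.)
\item[(3)] If $\gc\subseteq\pcf(\ga)$ is progressive, then
$\pcf(\gc)\subseteq\pcf(\ga)$. Moreover, each $\tau\in\pcf(\gc)$ belongs to
$\pcf(\gd)$ for some $\gd\subseteq\gc$ with $|\gd|\le|\ga|$.
\item[(4)] If $\ga$ is an interval of regular cardinals, then so is $\pcf(\ga)$. If
in addition $\ga$ has no largest element and $\min(\ga)^{|\ga|}<\sup(\ga)$, then
$\max\pcf(\ga)=\sup(\ga)^{|\ga|}$.
\end{description}
\end{Fact}

Under Hypothesis \ref{hyp} we have $\mu^{\aleph_0}=2^\mu$. So (4) gives
$\max\pcf(\ga)=2^\mu$ whenever $\ga$ is a progressive final segment of
$\Reg\cap\mu$.

\begin{Fact}[Shelah]\label{pp}\leavevmode
\begin{description}
\item[(1)] (\cite[II, 2.3]{Shg}) If $\tau$ is regular and
$\mu<\tau\le\tau'\in\PP(\mu)$, then $\tau\in\PP(\mu)$.
\item[(2)] (\cite[II, 1.5]{Shg}) If $\nu$ is singular of cofinality $\aleph_0$, then
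there are regular cardinals $\lambda_n<\nu$ and a $<^*$-increasing sequence of length
$\nu^+$ in $\prod_{n<\omega}\lambda_n$.
\item[(3)] (\cite[\S4]{Sh351}; see also \cite{Ei10}) Let $\sigma<\theta$ be regular.
Then the ordinals below $\theta^+$ of cofinality $\sigma$ form a set in the
approachability ideal $I[\theta^+]$. That is, there are a club $C\subseteq\theta^+$
and a sequence $\langle a_\beta:\beta<\theta^+\rangle$ such that every $\delta\in C$
of cofinality $\sigma$ has a cofinal subset $E$ of order type $\sigma$ with
$\{E\cap\gamma:\gamma<\delta\}\subseteq\{a_\beta:\beta<\delta\}$.
\end{description}
\end{Fact}

\begin{Discussion}
A cardinal $\tau\in\PP(\mu)$ either falls under Conclusion \ref{scale}, or can be
represented by countably many regular cardinals lying \emph{above} $\mu$. In the
second case we can take pointwise suprema of $\mu$ functions. When $\tau$ is the
successor of a regular cardinal, this yields a family satisfying (B) of Main Claim
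\ref{point}, and part (2) of the Theorem follows by induction. For part (1) we must
also handle $2^\mu=\nu^+$ with $\nu$ singular of uncountable cofinality. We do so by
combining, in a single product, the representations of cofinally many successors of
regular cardinals below $\nu$.
\end{Discussion}

\begin{Claim}\label{dichotomy}
If $\tau\in\PP(\mu)$, then at least one of the following holds:
\begin{description}
\item[(i)] there is a $<^*$-increasing sequence of length $\tau$ in ${}^\omega\mu$,
\item[(ii)] $\tau\in\pcf(\gd)$ for some countable $\gd\subseteq\Reg\cap(\mu,\tau)$.
\end{description}
\end{Claim}

\begin{proof}
Choose a countable $\ga\subseteq\Reg\cap\mu$ with $\min(\ga)>2^{\aleph_0}$ and
$\tau\in\pcf(\ga)$. By Fact \ref{pcf}(2), we may assume that $\tau=\max\pcf(\ga)$.
Fix the sequences $\langle f^\sigma_\gamma:\gamma<\sigma\rangle$ of Fact \ref{pcf}(2)
for $\sigma\in\pcf(\ga)$. Let $\gc=\pcf(\ga)\cap(\mu,\tau)$, so
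$|\gc|\le2^{\aleph_0}$. If $\tau\in\pcf(\gc)$, then (ii) holds by Fact \ref{pcf}(3).

Suppose that $\tau\notin\pcf(\gc)$. By Fact \ref{pcf}(1) and (3), there is a cofinal
$H\subseteq\prod\gc$ with $|H|<\tau$. (If $\gc$ is empty, take $H=\{\emptyset\}$.)
For $h\in H$ let
\[
x_h=\sup\{f^\sigma_{h(\sigma)}:\sigma\in\gc\}.
\]
Then $x_h\in\prod\ga$, since $|\gc|<\min(\ga)$. Let $D$ be an ultrafilter on $\ga$ of
cofinality $\tau$, and choose $x\in\prod\ga$ with $x_h<_Dx$ for all $h\in H$. As $H$
is cofinal, there is $h\in H$ such that $x<_{D'}f^\sigma_{h(\sigma)}$ whenever
$\sigma\in\gc$ and $D'$ has cofinality $\sigma$. For this $h$, the set
\[
\gb=\{i\in\ga:x_h(i)<x(i)\}
\]
belongs to $D$, but to no ultrafilter whose cofinality is in $\gc$.

The set $\gb$ is unbounded in $\mu$, since otherwise $|\prod\gb|<\mu<\tau$. Let
$\gb'\subseteq\gb$ be unbounded in $\mu$ and of order type $\omega$. Consider a
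nonprincipal ultrafilter on $\ga$ containing $\gb'$. Any family of fewer than $\mu$
members of $\prod\ga$ is bounded on a final segment of $\gb'$, so the cofinality of
this ultrafilter is at least $\mu$. Being regular, it exceeds $\mu$. It is at most
$\tau$ and is not in $\gc$, so it equals $\tau$. Thus
$\langle f^\tau_\gamma\rest\gb':\gamma<\tau\rangle$ is increasing modulo every
nonprincipal ultrafilter on $\gb'$, and hence modulo the finite sets. This gives (i).
\end{proof}

\begin{Claim}\label{rank}
Suppose that $\gd$ is a set of regular cardinals above $\mu$ with $|\gd|<\mu$. Suppose
also that $\tau\in\pcf(\gd)$, where $\tau=\theta^+$ and $\theta>\mu^+$ is regular. Then
there is a function $\rk:\prod\gd\to\tau$ such that
\begin{description}
\item[(a)] $x\le y$ implies $\rk(x)\le\rk(y)$,
\item[(b)] the range of $\rk$ is unbounded in $\tau$,
\item[(c)] $\rk$ takes at most $\mu$ values on any box contained in $\prod\gd$.
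\end{description}
\end{Claim}

\begin{proof}
Let $D$ be an ultrafilter on $\gd$ of cofinality $\tau$. Let $C$ and
$\langle a_\beta:\beta<\tau\rangle$ be given by Fact \ref{pp}(3) for $\sigma=\mu^+$.
The supremum of at most $\mu$ members of $\prod\gd$ is again in $\prod\gd$. So we can
choose by recursion a $<_D$-increasing and cofinal sequence
$\langle f_\gamma:\gamma<\tau\rangle$ in $\prod\gd$ such that
\begin{equation}\label{sup}
\sup\{f_\varepsilon:\varepsilon\in a_\beta\}<_Df_\gamma
\quad\text{whenever }\beta<\gamma,\ a_\beta\subseteq\gamma
\text{ and }|a_\beta|\le\mu.
\end{equation}
Indeed, at each stage there are fewer than $\tau$ functions to dominate. Let
\[
\rk(x)=\min\{\gamma\in C:x<_Df_\gamma\}.
\]
Then (a) is immediate, and (b) holds since $\rk(f_\gamma)>\gamma$.

Suppose that (c) fails for a box $A=\prod_{i\in\gd}A_i$. Let $R$ consist of the first
$\mu^+$ values of $\rk$ on $A$, and let $\delta=\sup(R)$. Then $\delta\in C$ and
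$\cf(\delta)=\mu^+$. Take $E\subseteq\delta$ as in Fact \ref{pp}(3), and for
$\gamma<\delta$ put
\[
s_\gamma=\sup\{f_\varepsilon:\varepsilon\in E\cap\gamma\}.
\]
These functions are pointwise nondecreasing in $\gamma$. There are at most $\mu$ pairs
$(i,\xi)$ with $i\in\gd$ and $\xi\in A_i$. Hence there is $\gamma^*<\delta$ such that,
for all these pairs and all $\gamma<\delta$,
\begin{equation}\label{stable}
\xi<s_\gamma(i)\ \Longrightarrow\ \xi<s_{\gamma^*}(i).
\end{equation}

We have $E\cap\gamma^*=a_\beta$ for some $\beta<\delta$. Choose $\gamma\in R$ above
$\beta$ and $\gamma^*$. By (\ref{sup}), $s_{\gamma^*}<_Df_\gamma$. Next choose $x\in A$
with $\gamma<\rk(x)<\delta$, and $\varepsilon\in E$ above $\rk(x)$. Since $\gamma\in C$,
the definition of $\rk(x)$ gives
\[
s_{\gamma^*}<_Df_\gamma\le_Dx<_Df_\varepsilon\le s_{\varepsilon+1}.
\]
So $s_{\gamma^*}(i)<x(i)<s_{\varepsilon+1}(i)$ for some $i\in\gd$. As $x(i)\in A_i$,
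this contradicts (\ref{stable}).
\end{proof}

\begin{Claim}\label{successors}
If $\tau\in\PP(\mu)$ is the successor of a regular cardinal, then
$\tau\nrightarrow[\mu^+]^2_{\aleph_0}$.
\end{Claim}

\begin{proof}
We argue by induction on $\tau=\theta^+$. If (i) of Claim \ref{dichotomy} holds, we are
done by Conclusion \ref{scale}. So let $\gd$ be as in (ii). Since $\tau\notin\gd$, any
ultrafilter on $\gd$ of cofinality $\tau$ is nonprincipal. Hence $\gd$ is infinite, and
we may assume that $\theta\notin\gd$. Thus $\gd\subseteq(\mu,\theta)$, and in particular
$\theta>\mu^+$.

Let $\langle\lambda_n:n<\omega\rangle$ enumerate $\gd$ without repetitions. For each $n$
we have $\lambda_n^+<\tau$, and $\lambda_n^+\in\PP(\mu)$ by Fact \ref{pp}(1). The
induction hypothesis for $\lambda_n^+$ therefore gives
$\lambda_n\nrightarrow[\mu^+]^2_{\aleph_0}$. Let $\rk$ be as in Claim \ref{rank}. By (b),
there are $\tau$ members of $\prod\gd$ on which $\rk$ is injective. By (c), no box
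contains $\mu^+$ of them. Now apply Main Claim \ref{point}(B).
\end{proof}

\begin{Claim}\label{parttwo}
Part (2) of the Theorem holds.
\end{Claim}

\begin{proof}
Let $\lambda\le\pp(\mu)$. If $\lambda\le\mu$, there is nothing to prove. If $\lambda$ is
regular and $\mu<\lambda<\pp(\mu)$, then $\lambda^+\in\PP(\mu)$ by Fact \ref{pp}(1), and
we apply Claim \ref{successors} to $\lambda^+$. If $\lambda$ is singular, the regular
case and Observation \ref{singular} give the result.

It remains to consider $\lambda=\pp(\mu)=\nu^+$. Then $\lambda\in\PP(\mu)$. If $\nu$ is
regular, Claim \ref{successors} applies. If $\cf(\nu)=\aleph_0$, take the sequence given
by Fact \ref{pp}(2). The cardinals $\lambda_n$ there are below $\pp(\mu)$, so Main Claim
\ref{point}(A) applies.
\end{proof}

\begin{Claim}\label{partone}
Part (1) of the Theorem holds.
\end{Claim}

\begin{proof}
Let $\ga$ be a countable final segment of $\Reg\cap\mu$ with $\min(\ga)>2^{\aleph_0}$,
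and let $\lambda=2^\mu$. By Fact \ref{pcf}(4), $\lambda=\max\pcf(\ga)$. An ultrafilter on
$\ga$ of cofinality $\lambda$ contains no bounded subset of $\mu$, so $\lambda=\pp(\mu)$.
Again by Fact \ref{pcf}(4), the set $\gc=\Reg\cap(\mu,\lambda)$ is contained in
$\pcf(\ga)$. So $|\gc|\le2^{\aleph_0}$, and $\lambda$ is not weakly inaccessible. By
Claim \ref{parttwo}, we may therefore assume that $\lambda=\nu^+$, where $\nu$ is
singular and $\rho=\cf(\nu)$ is uncountable. Then $\nu>\mu$ and $\gc$ is cofinal in
$\nu$, so $\rho\le2^{\aleph_0}<\mu$. We shall verify the hypotheses of Main Claim
\ref{point}(B).

\medskip\noindent
\emph{Choice of the product.}
The cardinal $\max\pcf(\gc)$ is regular and at least $\nu$, and it is at most $\lambda$
by Fact \ref{pcf}(3). So it equals $\lambda$. Let $\gd$ be the shortest initial segment
of $\gc$ with $\lambda\in\pcf(\gd)$. Since $\lambda\notin\gd$, removing one element of
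$\gd$ keeps $\lambda$ in its pcf. Hence $\gd$ has no largest element. By Fact
\ref{pcf}(3), $\lambda\in\pcf(\gd')$ for a countable $\gd'\subseteq\gd$, and by
minimality $\gd'$ is cofinal in $\gd$. We can therefore partition $\gd$ into nonempty
sets $\gd_n$ for $n<\omega$, each contained in a proper initial segment of $\gd$. Then
\[
\lambda_n=\max\pcf(\gd_n)<\lambda,
\]
so $\lambda_n\nrightarrow[\mu^+]^2_{\aleph_0}$ by Claim \ref{parttwo}. Choose a cofinal
$H_n\subseteq\prod\gd_n$ of size $\lambda_n$, and a bijection $\pi_n:H_n\to\lambda_n$.
The set
\[
X=\{x\in\textstyle\prod\gd:\ x\rest\gd_n\in H_n\text{ for all }n<\omega\}
\]
is cofinal in $\prod\gd$.

\medskip\noindent
\emph{Choice of the functions.}
The set $\gd$ is a progressive interval of regular cardinals beginning with $\mu^+$, and
$\lambda\in\pcf(\gd)$. So $\gc\subseteq\pcf(\gd)$ by Fact \ref{pcf}(4). Fix an increasing
sequence $\langle\theta_j:j<\rho\rangle$ of regular cardinals above $\mu^+$ with supremum
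$\nu$. For each $j$, let $\rk_j:\prod\gd\to\theta_j^+$ be given by Claim \ref{rank}.

By recursion on $\beta<\lambda$ we choose $x_\beta\in X$ such that
\begin{equation}\label{increase}
\alpha<\beta\ \Longrightarrow\ \rk_j(x_\alpha)<\rk_j(x_\beta)
\text{ for all large enough }j<\rho.
\end{equation}
At stage $\beta$, write $\beta$ as an increasing union $\bigcup_{j<\rho}G_j$ with
$|G_j|\le\theta_j$. By Claim \ref{rank}(b), there is $y_j\in\prod\gd$ such that
$\rk_j(y_j)>\rk_j(x_\alpha)$ for all $\alpha\in G_j$. Since $\rho<\min(\gd)$, we can
choose $x_\beta\in X$ with $x_\beta\ge\sup_{j<\rho}y_j$. Then (\ref{increase}) follows
from Claim \ref{rank}(a). Now define
\[
f_\alpha(n)=\pi_n(x_\alpha\rest\gd_n).
\]
These are $\lambda$ distinct members of $\prod_{n<\omega}\lambda_n$.

\medskip\noindent
\emph{Verification of (B).}
Suppose that $Y\subseteq\lambda$ has size $\mu^+$ and that the $f_\alpha$ for
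$\alpha\in Y$ lie in a box. For $i\in\gd_n$, the value $x_\alpha(i)$ is determined by
$f_\alpha(n)$. So the $x_\alpha$ for $\alpha\in Y$ lie in a box contained in $\prod\gd$.
By Claim \ref{rank}(c), for each $j<\rho$ there is an injection
\[
e_j:\{\rk_j(x_\alpha):\alpha\in Y\}\to\mu.
\]
For $\alpha\in Y$ define $z_\alpha:\rho\to\mu$ by $z_\alpha(j)=e_j(\rk_j(x_\alpha))$. As
$\rho$ is regular and uncountable while $\cf(\mu)=\aleph_0$, there is an unbounded
$u_\alpha\subseteq\rho$ on which $z_\alpha$ is bounded below $\mu$. Since $\mu$ is a
strong limit, there are only $\mu$ partial functions from $\rho$ to $\mu$ with bounded
range. Hence $z_\alpha\rest u_\alpha=z_\beta\rest u_\beta$ for some $\alpha<\beta$ in
$Y$. Then $\rk_j(x_\alpha)=\rk_j(x_\beta)$ for unboundedly many $j<\rho$, contrary to
(\ref{increase}).

So (B) holds, and Main Claim \ref{point} gives
$\lambda\nrightarrow[\mu^+]^2_{\aleph_0}$.
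\end{proof}

\noindent\emph{End of the proof of Theorem \ref{main}.}
Only part (3) is left. If $\mu<\aleph_\mu$, then there are fewer than $\mu$ cardinals
below $\mu$, so $\Reg\cap\mu$ has a progressive final segment $\ga$. By Fact
\ref{pcf}(1) and (4), $\cf(\prod\ga,\le)=2^\mu$, and Claim \ref{threecol} applies.

Suppose now that $\pp(\mu)=^+2^\mu$. If $2^\mu$ is singular, then $2^\mu=\pp(\mu)$, and
part (2) gives even $\aleph_0$ colours. If $2^\mu$ is regular, then $2^\mu\in\PP(\mu)$.
So $\cf(\prod\ga,\le)\ge2^\mu$ for some countable $\ga\subseteq\Reg\cap\mu$, and Claim
\ref{threecol} applies again.\hfill$\square$

\begin{Conclusion}
Suppose that $\mu$ is a singular strong limit of cofinality $\aleph_0$ and that
$2^\mu\rightarrow[\mu^+]^2_3$. Then $\mu=\aleph_\mu$, and either $\pp(\mu)<2^\mu$, or
$2^\mu$ is a weakly inaccessible cardinal outside $\PP(\mu)$. In both cases there are
uncountably many fixed points of the aleph function between $\mu$ and $2^\mu$.
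\end{Conclusion}

\begin{proof}
By Theorem \ref{main}(3), $\mu=\aleph_\mu$ and some regular cardinal in $(\mu,2^\mu]$ is
not in $\PP(\mu)$. If $\pp(\mu)=2^\mu$, then by Fact \ref{pp}(1) this cardinal is $2^\mu$
itself. It is then a regular limit cardinal, and so a limit of uncountably many fixed
points above $\mu$. If $\pp(\mu)<2^\mu=\mu^{\aleph_0}$, then there are uncountably many
fixed points between $\mu$ and $\pp(\mu)$, by Shelah \cite[IX, 5.9]{Shg}.
\end{proof}

\end{document}
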